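\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{probA}{Problem 5}
\newtheorem*{probB}{Problem $\mathbf{5}_k$}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\lap}{\lessapprox}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tf}{tf}

\begin{document}

\title[The fifth Busemann-Petty problem in higher codimension]
{A solution to the fifth Busemann-Petty problem for sections of almost proportional codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An origin-symmetric convex body in $\R^n$ whose polar is a dilate of its $k$-intersection body is shown to be an ellipsoid, provided that $k\le n/(C\log n)^C$. The case $k=1$ is the fifth Busemann-Petty problem. Near the Euclidean ball, the same conclusion holds if and only if $n\ne 2k$.
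\end{abstract}

\maketitle

\section{Introduction}

The fifth of the ten questions that Busemann and Petty \cite{BP} published in 1956 can be stated in this way.

\begin{probA}
Let $K\subset\R^n$, $n\ge3$, be an origin-symmetric convex body such that $h_K(\theta)\vol_{n-1}(K\cap\theta^\perp)$ is constant on $S^{n-1}$. Is $K$ necessarily an ellipsoid?
\end{probA}

Here $h_K$ is the support function of $K$. Alfonseca, Nazarov, Ryabogin and Yaskin \cite{ANRY} answered this question, and also the eighth one, affirmatively for bodies near the Euclidean ball. Shao \cite{S5,S8} has recently removed the closeness assumption from both results, by computer-assisted proofs.

The central chord of the polar body $K^\circ$ in the direction $\theta$ has length $2/h_K(\theta)$. So Problem 5 is the case $k=1$ of a question about sections of arbitrary codimension.

\begin{probB}
Let $1\le k\le n-1$, and let $K\subset\R^n$ be an origin-symmetric convex body such that, for some constant $C$,
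\begin{equation}\label{main}
\vol_{n-k}(K\cap E^\perp)=C\,\vol_k(K^\circ\cap E)
\end{equation}
for all $k$-dimensional subspaces $E\subset\R^n$. Is $K$ necessarily an ellipsoid?
\end{probB}

In Koldobsky's terminology \cite{K}, condition \eqref{main} says that $K^\circ$ is a dilate of the $k$-intersection body of $K$. All centered ellipsoids satisfy it. Passing from $K$ to $K^\circ$ replaces $k$ by $n-k$. We know of no earlier results on this question for $2\le k\le n-2$.

Our main result is the following.

\begin{theorem}
Let $1\le k\le n-1$.

\textnormal{(i)} There is an absolute constant $C_*$ such that if
\[
\min(k,n-k)\le\frac{n}{(C_*\log n)^{C_*}},
\]
then every origin-symmetric convex body satisfying \eqref{main} is an ellipsoid.

\textnormal{(ii)} If $n\ne2k$, then every origin-symmetric convex body that satisfies \eqref{main} and lies in a small enough Banach-Mazur neighborhood of the Euclidean ball is an ellipsoid.

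\textnormal{(iii)} If $n=2k$, then every such neighborhood contains an origin-symmetric convex body that satisfies \eqref{main} and is not an ellipsoid.
\end{theorem}

Part (i) assumes neither smoothness nor closeness to the ball, and by (iii) its range is optimal up to the logarithmic factor. Parts (ii) and (iii) settle the local problem for all $n$ and $k$. For $n=2$, the bodies in (iii) are bounded by the classical Radon curves \cite{R}. We do not know whether the global answer is positive whenever $n\ne2k$. In particular, (i) says nothing in small dimensions, where \cite{S5} covers $k=1$ and $k=n-1$. The eighth problem is not considered here.

Most of the paper is devoted to (i). As in the high-dimensional part of \cite{S5}, we play two bounds for a volume deficit against each other, one coming from Gaussian transport and the other from a change of variables involving a Hessian. For $k=1$, that Hessian can be estimated by expanding the Radon transform in spherical harmonics. For large $k$, the relevant transform does not preserve positivity, and we do not know in advance that its output is nearly constant. Instead, we use the Plancherel theorem to express the Hessian exactly through four weakly interacting copies of the body. Spherical harmonics enter only at the last step. Part (ii) is an application of the contraction lemma of \cite{ANRY}. The results on log-concave measures that we need are stated in Appendix I.

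\section{The analytic reformulation}\label{sec:an}

We may assume that $k\le n/2$. Let $\|\cdot\|_K$ be the norm with unit ball $K$, let $\rho$ be the radial function of $K$, and let $h=h_K$ be extended $1$-homogeneously. Let $\sigma$ be the uniform probability measure on $S^{n-1}$. Put
\[
u(x)=\|x\|_K^{k-n},\qquad w(\xi)=h(\xi)^{-k}.
\]
By \cite[Theorem 4.6]{K}, condition \eqref{main} holds if and only if the distributional Fourier transform $\widehat u$ is a positive multiple of $w$. Replacing $K$ by $TK$ replaces $u,w$ by $u\circ T^{-1}$, $w\circ T^*$, so the problem is invariant under linear transformations.

For an even bounded function $v$ on $S^{n-1}$, the Fourier transform of its $(k-n)$-homogeneous extension is $c_{n,k}$ times the $(-k)$-homogeneous extension of $\cF v$. Here $\cF$ multiplies spherical harmonics of degree $2j$ by $(-1)^j\lambda_j$ (see \cite[Chapter IV]{SW}), where
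\begin{equation}\label{lambda}
\lambda_j=\prod_{i=0}^{j-1}\frac{k+2i}{n-k+2i}\le\Big(\frac{n-k}{n-k+2j}\Big)^{(n-2k)/2}.
\end{equation}
Thus, on the sphere,
\begin{equation}\label{eq}
\frac{w}{\int w\,d\sigma}=\frac{\cF u}{\int u\,d\sigma}.
\end{equation}

From now until the end of Section \ref{sec:sol}, we put
\[
\tau=k/n,\qquad L=\log n,
\]
and assume that $\tau\le(C_*L)^{-C_*}$ with $C_*$ large. Then $n$ is as large, and $\tau L^C$ is as small, as we wish. The letters $c,C$ denote positive absolute constants, independent of $C_*$. We write $a\lesssim b$ for $a\le Cb$ and $a\lap b$ for $a\le CL^Cb$. A quantity is called \emph{negligible} if it is $\lesssim n^Ce^{-cL^2}$. Such a quantity is smaller than any fixed power of $\tau$.

For a matrix, $|\cdot|$ is the Hilbert-Schmidt norm, $\|\cdot\|$ is the operator norm, and $\tf$ is the trace-free part. Euclidean derivatives are denoted by $D$, and spherical ones by $\nabla$ and $\Delta$.

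By \eqref{lambda} and \eqref{eq}, $w\in W^{2,2}(S^{n-1})$. Since $w$ is positive and Lipschitz, $f=\log h|_{S^{n-1}}$ is in $W^{2,2}$ too. Our main object is the matrix
\[
M=h^{-2}D^2(h^2/2)=D^2\log h+2D\log h\otimes D\log h.
\]
At a point $\theta\in S^{n-1}$, in the decomposition $\R\theta\oplus\theta^\perp$,
\[
M=\begin{bmatrix}1&(\nabla f)^*\\ \nabla f&I+\nabla^2f+2\nabla f\otimes\nabla f\end{bmatrix}.
\]
By convexity $M\ge0$, so $M\ge M\theta\otimes M\theta$ and $\|M\|\ge1+|\nabla f|^2$. Hence $|\nabla f|^2\le|M-I|$, and
\begin{equation}\label{point}
|\nabla^2f|\le3|M-I|,\qquad \tr(M-I)=\Delta f+2|\nabla f|^2.
\end{equation}

The map $\mathcal T=D(h^2/2)$ satisfies, almost everywhere,
\begin{equation}\label{T}
\|\mathcal Ty\|_K=h(y),\qquad |\mathcal T\theta|=h^2\sqrt{1+|\nabla f|^2}.
\end{equation}
We will combine \eqref{T} with the area inequality $\vol_n(D\Psi(\Omega))\ge\int_\Omega\det D^2\Psi$, valid for every convex function $\Psi$ and Borel set $\Omega$ (see \cite{Mc}).

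Finally, let
\[
b=\Big(\int h^{-4k}d\sigma\Big)^{-1/(2k)},\qquad g=b^{2k}h^{-4k},\qquad d\nu=g\,d\sigma,
\]
so that $\nu$ is a probability measure. We measure the distance from $K$ to a ball by three finite, non-negative, dilation invariant quantities:
\[
A=\int|M-I|^2d\nu,\quad \eta=\int\log g\,d\nu,\quad
\delta=\log\frac{\vol_n(\sqrt bB_2^n)}{\vol_n(K\cap\sqrt bB_2^n)}.
\]

\section{Four copies of the body}

Let $x=(x_1,\dots,x_4)\in(\R^n)^4$ be a random vector with density proportional to
\[
u(x_1)u(x_2)u(x_3)u(x_4)\,e^{-|x_1+x_2+x_3+x_4|^2/2}.
\]
Since $u$ is comparable to the Riesz kernel $|x|^{k-n}$ and $4k+4<n$, this function is integrable and has finite fourth moments. Let $G$ be an independent standard Gaussian vector in $\R^n$, and put
\[
S=x_1+x_2,\qquad S'=x_3+x_4,\qquad U=x_1-x_2,
\]
\[
Y=\frac{S-S'}2,\qquad Z=Y+\frac G2,\qquad Q=(k+1)\,U\otimes U-S\otimes S.
\]
The identity
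\begin{equation}\label{split}
\tfrac12|S+S'|^2+2|Z-Y|^2=|S-Z|^2+|S'+Z|^2
\end{equation}
shows that, given $Z$, the pairs $(x_1,x_2)$ and $(-x_3,-x_4)$ are independent and identically distributed.

\begin{lemma}\label{planch}
We have
\begin{equation}\label{pl1}
k^2\tau^2\int|\tf M|^2d\nu\le\E\big|\E[\tf Q\mid Z]\big|^2
\end{equation}
and, for every $m\in\R$,
\begin{equation}\label{pl2}
\int\Big(\frac{k^2(1+|\nabla f|^2)}{n-4k-2}-m\Big)^2d\nu\le\E(\ip{x_1}{x_2}+m)^2.
\end{equation}
\end{lemma}

\begin{proof}
For an even polynomial $p(x_1,x_2)$ of degree at most $2$, let
\[
v_p(s)=\int p(y,s-y)u(y)u(s-y)\,dy.
\]
The functions $y^\alpha u(y)$, $|\alpha|\le2$, and $v_p$ belong to $L^1+L^2$, so the convolution theorem applies to them. Write $\widehat v_p=\widetilde p\,\widehat v_1$, and note that $\widehat v_1$ is a multiple of $w^2$. The correspondence $p\mapsto\widetilde p$ takes $x_1\otimes x_1$ and $x_2\otimes x_2$ to $-D^2w/w$, and $x_1\otimes x_2$ to $-Dw\otimes Dw/w^2$. Therefore it takes
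\[
U\otimes U\mapsto2kD^2\log h,\qquad S\otimes S\mapsto2kD^2\log h-4k^2D\log h\otimes D\log h,
\]
\[
Q\mapsto2k^2M,\qquad \ip{x_1}{x_2}\mapsto-k^2|D\log h|^2.
\]

Let $\xi$ have density proportional to $w^4e^{-|\xi|^2/2}$. Since
\[
\iint v_p(s)v_p(s')e^{-|s+s'|^2/2}ds\,ds'=(2\pi)^{-n/2}\int\widehat v_p(\xi)^2e^{-|\xi|^2/2}d\xi,
\]
division by the same identity for $p=1$ gives
\[
\E\,\widetilde p(\xi)^2=\E\,p(x_1,x_2)p(x_3,x_4)=\E\big(\E[p(x_1,x_2)\mid Z]\big)^2.
\]
The direction of $\xi$ has law $\nu$ and is independent of $|\xi|$. Also, $\E|\xi|^{-4}\ge n^{-2}$ and $\E|\xi|^{-2}=(n-4k-2)^{-1}$. Summing over the entries $p$ of $\tf Q$, we get \eqref{pl1}. Taking $p=\ip{x_1}{x_2}+m$ and applying Jensen's inequality on both sides, we get \eqref{pl2}.
\end{proof}

The vector $x$ is not log-concave, but it is a mixture of log-concave vectors. Let $F(y)=e^{-\|y\|_K^2/2}$. For $r\in(0,\infty)^4$ and $X=(X_1,\dots,X_4)$, put $\Sigma_r=\sum r_iX_i$ and
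\[
dP_r=\frac1{\cZ(r)}\prod_{i=1}^4F(X_i)\,e^{-|\Sigma_r|^2/2}\,dX,
\]
where $\cZ(r)$ is the normalizing constant. The function $u(y)$ is a multiple of $\int_0^\infty F(y/s)s^{k-n-1}ds$. Hence we may realize $x$ as
\[
x_i=r_iX_i,
\]
where $r$ has density proportional to $\cZ(r)\prod r_i^{k-1}$ and, given $r$, the vector $X$ has law $P_r$. Expectation given $r$ is denoted by $\E_r$. The index $1$ stands for $r=(1,1,1,1)$.

\section{The choice of position}

Let $\Sigma$ be the sum of four independent vectors with densities proportional to $F$. The function
\[
T\mapsto|\det T|^{4\tau}\,\E e^{-|T\Sigma|^2/2}
\]
attains its maximum on $GL(n)$. Indeed, all marginals of $\Sigma$ have uniformly bounded densities. So this function is at most a constant depending on $K$ times $\prod t_i^{4\tau}\min(1,1/t_i)$, where $t_i$ are the singular values of $T$.

We replace $K$ by its image under a maximizer, and keep this position through Section \ref{sec:back}. The vanishing of the first variation means that
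\begin{equation}\label{pos}
\E_1\,\Sigma_1\otimes\Sigma_1=4\tau I.
\end{equation}
In particular, $\E_1\ip{\Sigma_1}{X_i}=k$ for each $i$. Put
\[
a=\E_1[Y\mid Z],\qquad J=\E_1\,a\otimes a.
\]

\begin{lemma}\label{cov}
We have
\begin{equation}\label{blocks}
\E_1X_i\otimes X_i=\tau I+\tfrac34J,\qquad \E_1X_i\otimes X_j=-\tfrac14J\quad(i\ne j),
\end{equation}
and $\|J\|\lap\tau^2$. Thus $\tau I\le\Cov X\le2\tau I$ under $P_1$. Moreover, $\sqrt{\tau/n}\le h\lesssim n\sqrt\tau$ on $S^{n-1}$.
\end{lemma}

\begin{proof}
By \eqref{split}, given $Z$, the vectors $S$ and $-S'$ are independent with mean $a$. So $\E_1S\otimes S'=-J$. The $X_i$ are exchangeable, and \eqref{blocks} follows from \eqref{pos}. Consequently,
\[
\Cov Y=\tau I+J,\qquad \E_1\Cov(Y\mid Z)=\tau I.
\]

As a function of $Z$, the vector $a$ has derivative $4\Cov(Y\mid Z)$. The Poincar\'e inequality (F1) gives, for every unit vector $e$,
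\begin{equation}\label{Je}
\ip{Je}e\lesssim L(1+\|J\|)\,\E_1|\Cov(Y\mid Z)e|^2.
\end{equation}
By (F2), $\Cov(Y\mid Z)\le I/4$, so the last expectation is at most $\tau$. Hence $\|J\|\lesssim\tau L$. Now Lemma \ref{op} of Appendix II shows that this expectation is $\lap\tau^2$, and \eqref{Je} improves to $\|J\|\lap\tau^2$.

Integration by parts in $X_1$ gives $\E_1\|X_1\|_K^2=n-k$. Therefore $\tau\le\E_1\ip{X_1}\theta^2\le nh(\theta)^2$.

Finally, let $y\in K$ and $X^0=(y,-y,0,0)$. The convex function $\mathcal V=\frac12\sum\|X_i\|_K^2+\frac12|\Sigma_1|^2\ge0$ satisfies $\mathcal V(X^0)\le1$. The substitution $X\mapsto(1-\varepsilon)X+\varepsilon X^0$, with $\varepsilon=1/(4n)$, gives
\[
\E_1|\ip Xe|\ge(1-\varepsilon)^{4n}\exp(-\varepsilon)\,\varepsilon|\ip{X^0}e|
\]
for every unit $e\in\R^{4n}$. Thus $|y|\lesssim n\sqrt\tau$.
\end{proof}

By Lemma \ref{cov} and (F1), every quadratic form satisfies
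\begin{equation}\label{quad}
\Var_{P_1}\ip{BX}X\lap\tau^2|B|^2.
\end{equation}

\section{Freezing the radii}

We now show that only the values of $r$ in the window
\[
\cW=\{r\in(0,\infty)^4:\ |r_i-1|\le2L/\sqrt k\ \text{ for all }i\}
\]
matter, and that for these values $P_r$ behaves like $P_1$.

\begin{lemma}\label{radii}
If $r\in\cW$ and $p$ is a polynomial in $X$ of degree at most $2$, then
\begin{equation}\label{comp}
(\E_r|p|^8)^{1/8}\lesssim(\E_1p^2)^{1/2}.
\end{equation}
In particular, $\|\Cov X\|\lesssim\tau$ under $P_r$. Moreover, $\E[(1+|x|^4)\mathbf 1_{r\notin\cW}]$ is negligible.
\end{lemma}

\begin{proof}
Suppose that the total variation distance between $P_r$ and $P_1$ is at most $1/4$. Then the $P_r$-median of $|p|$ is at most $3(\E_1p^2)^{1/2}$, and \eqref{comp} follows from (F3).

Let $r\in\cW$, $\varepsilon=r-1$, $r(t)=1+t\varepsilon$ and $\Psi_t=\ip{\Sigma_{r(t)}}{\Sigma_\varepsilon}$, $0\le t\le1$. The logarithmic derivative in $t$ of the density of $P_{r(t)}$ is $\E_{r(t)}\Psi_t-\Psi_t$. By \eqref{quad}, $\Var_{P_1}\Psi_t\lap\tau^2n/k=\tau$. So, as long as the distance from $P_{r(t)}$ to $P_1$ is at most $1/4$, we have
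\[
\E_{r(t)}|\Psi_t-\E_1\Psi_t|\lap\sqrt\tau,
\]
and the distance grows with speed less than $1/10$. Hence it never reaches $1/4$, and \eqref{comp} is proved. Since $\frac d{dt}\log\cZ(r(t))=-\E_{r(t)}\Psi_t$, we also obtain
\begin{equation}\label{Zr}
\Big|\log\frac{\cZ(r)}{\cZ(1)}+k\sum\varepsilon_i+\frac12\E_1|\Sigma_\varepsilon|^2\Big|\le1.
\end{equation}
Here $\E_1|\Sigma_\varepsilon|^2\le2k|\varepsilon|^2$. Integrating over $|\varepsilon_i|\le1/(10\sqrt k)$, we see that
\begin{equation}\label{mass}
\int\cZ(r)\prod r_i^{k-1}dr\gtrsim k^{-2}\cZ(1).
\end{equation}

For an upper bound, write $\cZ(r)=\E\prod\widehat F(r_iG)$. By H\"older's inequality,
\begin{equation}\label{hold}
\cZ(r)\prod r_i^k\le\cZ(1)\prod\zeta(r_i),\qquad
\zeta(s)=s^k\Big(\frac{\cZ(s,s,s,s)}{\cZ(1)}\Big)^{1/4}.
\end{equation}
For $|s-1|\le2L/\sqrt k$, estimate \eqref{Zr} gives
\[
\zeta(s)\le2\big(se^{(1-s^2)/2}\big)^k\le2\min\big(2s,e^{-k(s-1)^2/2}\big).
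\]
Thus $\zeta\le e^{-L^2/4}$ at $s=1+L/\sqrt k$ and, if $k>4L^2$, also at $s=1-L/\sqrt k$. By (F4), $\log\zeta$ is a concave function of $\log s$, and $\zeta(1)=1$. Therefore
\[
\zeta(s)\le e^{-L^2/8}\min(s,1/s)^{L/8}\qquad\text{if }s>0,\ |s-1|>2L/\sqrt k.
\]

Finally, $\E_r|X|^4\le n^C$ for every $r$. Indeed, $|X_i|\lesssim n\|X_i\|_K$ by Lemma \ref{cov}, and the $2$-homogeneous function $\frac12\sum\|X_i\|_K^2+\frac12|\Sigma_r|^2$ has the Gamma distribution with parameter $2n$ under $P_r$. The last claim of the lemma now follows from \eqref{mass} and \eqref{hold}.
\end{proof}

\section{From the Hessian to the volume}

\begin{lemma}\label{volume}
We have
\[
n\int|\nabla f|^2d\nu\lesssim A,\qquad \eta\lesssim\tau^2A,\qquad \delta\lap A+1.
\]
\end{lemma}

\begin{proof}
The density proportional to $h^{-4k}e^{-|y|^2/2}$ is a mixture of the even densities proportional to $e^{-th^2-|y|^2/2}$, $t>0$. By (F2), each of them satisfies $\E|v|^2\le\E|Dv|^2$ for odd vector fields $v$, and hence so does the mixture. For $v(y)=|y|\nabla f(y/|y|)$, this reads
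\[
(n-4k)\int|\nabla f|^2d\nu\le\int\big(|\nabla^2f|^2+2|\nabla f|^2\big)d\nu.
\]
The first estimate follows by \eqref{point}. The second one follows from the logarithmic Sobolev inequality on the sphere, which gives $\eta\lesssim\frac{k^2}n\int|\nabla f|^2d\nu$.

To prove the third, dilate $K$ temporarily so that $b=1$. By Lemma \ref{cov}, we then have $n^{-2}\le h\le n^2$ on the sphere. The map $y\mapsto\mathcal Ty+n^{-5}y$ takes the set $\{h(y)\le1,\ |\mathcal Ty|\le1\}$ into $(1+\frac1n)(K\cap B_2^n)$. The area inequality and \eqref{T} yield
\begin{align*}
e^{1-\delta}&\ge\int\det(h^2M+n^{-5}I)\max(h,|\mathcal T|)^{-n}d\sigma\\
&\ge\int\det(M+n^{-9}I)\min(1,h)^n(1+|\nabla f|^2)^{-n/2}g^{-1}d\nu.
\end{align*}
We apply Jensen's inequality and estimate the logarithms of the four factors.

For $t\ge0$, we have $\log(t+n^{-9})\ge t-1-CL(t-1)^2$. Integration by parts in \eqref{point} gives
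\[
\int\tr(M-I)\,d\nu=(4k+2)\int|\nabla f|^2d\nu\ge0.
\]
So the determinant contributes at least $-CLA$. Next, $n\log\min(1,h)=-(\log g)_+/(4\tau)$, and by Pinsker's inequality
\[
\int(\log g)_+d\nu\le\eta+\int(1-g)_+d\sigma\le\eta+\sqrt\eta\lesssim\tau(A+1).
\]
The last two factors contribute at least $-CA$ and $-\eta$, respectively.
\end{proof}

\section{From the volume to the entropy}

Let $\Gamma_r$ be the Gaussian measure with density proportional to
\[
\exp\Big(-\frac{|X|^2}{2b}-\frac{|\Sigma_r|^2}2\Big).
\]
It is the measure $P_r$ of the ball $\sqrt bB_2^n$. We denote relative entropy by $H(\cdot|\cdot)$ and differential entropy by $\Ent$.

\begin{lemma}\label{entropy}
If $\delta<n$, then $b\lesssim\tau$ and $H(P_r|\Gamma_r)\lap\delta+\eta$ for all $r\in\cW$.
\end{lemma}

\begin{proof}
We first compare $b$ with $\tau$. Suppose that $b>b'=C_0\tau$. The set $\sqrt{nb'/b}\,(K\cap\sqrt bB_2^n)$ has volume at least $e^{-\delta}(b')^{n/2}$. When all $X_i$ lie in it, the integrand defining $\cZ(1)$ is at least $e^{-3n}$. Hence, by Lemma \ref{cov},
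\[
2n\log b'-4\delta-3n\le\log\cZ(1)\le\Ent P_1\le2n\log(4\pi e\tau).
\]
For a large absolute constant $C_0$, this contradicts $\delta<n$. So $b\lesssim\tau$.

In the other direction, $\int h^{-n}d\sigma\ge b^{-n/2}$, and the Blaschke-Santal\'o inequality gives $\int F\le(2\pi b)^{n/2}$. Under $P_1$, therefore,
\[
\Ent X_1\le\log\int F+\frac12\E_1\|X_1\|_K^2\le\frac n2\log(2\pi eb).
\]
Since $\Cov X_1\ge\tau I$, (F1) implies that $\tau\lap b$.

Now fix $r\in\cW$ and put $\varphi(y)=\frac{|y|^2}{2b}-\frac{\|y\|_K^2}2$. Then
\begin{equation}\label{Hphi}
H:=H(P_r|\Gamma_r)=\sum\E_r\varphi(X_i)-\log\int\prod e^{\varphi(X_i)}d\Gamma_r.
\end{equation}
The covariance of $\Gamma_r$ lies between $\frac b2I$ and $bI$, and its four marginals are $N(0,b_iI)$ with $b_i\in[\frac b2,b]$. Let $s=b_i/(2b)$. In polar coordinates,
\begin{align*}
\int e^{\varphi(X_i)/2}d\Gamma_r&=\int(1-s+sb\rho^{-2})^{-n/2}d\sigma\\
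&\ge\int\min(1,\rho/\sqrt b)^nd\sigma=e^{-\delta}.
\end{align*}
By the reverse H\"older inequality (F5), the integral in \eqref{Hphi} is at least $e^{-8\delta}$.

Let $W$ be the quadratic transport distance between $P_r$ and $\Gamma_r$ in the Euclidean norm in which $\Gamma_r$ is standard. That norm is at least $|\cdot|/\sqrt b$. Couple $X\sim P_r$ and $y\sim\Gamma_r$ optimally. Let $y_i'$ have density $g(\cdot/|\cdot|)$ with respect to $N(0,b_iI)$. By Talagrand's inequality (F6), we can couple it to $y_i$ so that $\E|y_i-y_i'|^2\le2b\eta$.

The functions $\|\cdot\|_K^2/2$ and $h^2/2$ are Legendre conjugate, so
\[
\varphi(X_i)\le\frac{|X_i-y_i'|^2}{2b}+\frac{h(y_i')^2-b|y_i'|^2}{2b^2}.
\]
The last term has non-positive mean, because $\int h^2d\nu=b\int g^{1-1/(2k)}d\sigma\le b$. We conclude that $2H\le(W+\sqrt{8\eta})^2+16\delta$. Since $W^2\le2H$,
\[
2H-W^2\le8\sqrt{H\eta}+8\eta+16\delta.
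\]
In the norm just used, $P_r$ has Poincar\'e constant $\lap\tau/b\lap1$. So $H\lap2H-W^2$ by (F6), and the lemma follows.
\end{proof}

\section{From the entropy back to the Hessian}\label{sec:back}

Put $\cE=1+\delta+\eta$. The next lemma provides the small factor that drives the proof. It comes from comparing $Z$ with a less noisy observation of $Y$.

\begin{lemma}\label{gain}
If $2\le\Lambda\le\tau^{-1/2}$ and $r\in\cW$, then
\[
\E_r\big|\E_r[\tf Q\mid Z]\big|^2\lap k^2\tau^2\Big(\frac\cE\Lambda+\Lambda^4\Big).
\]
\end{lemma}

\begin{proof}
We omit the index $r$. With independent standard Gaussian vectors $G',G''$, write
\[
Z'=Y+\frac{G'}{2\sqrt\Lambda},\qquad Z=Z'+sG'',\qquad s^2=\frac{1-1/\Lambda}4.
\]
Let $\mathbf C=\Cov(X\mid Z')$ and $a'=\E[X\mid Z']$. By Lemmas \ref{radii} and \ref{op}, $\E\|\mathbf C\|^4\lesssim\tau^4$, and both $\|\mathbf C\|$ and $\|\Cov(X\mid Z)\|$ are $\lesssim\tau$ outside events of negligible probability.

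\smallskip
\emph{The conditional covariance.} We claim that
\begin{equation}\label{g1}
\E|\mathbf C-\mathbf C_0|^2\lap\tau^2\cE
\end{equation}
for some constant matrix $\mathbf C_0$ whose sixteen $n\times n$ blocks are multiples of $I$. If $\delta\ge n$, take $\mathbf C_0=0$. Otherwise, let $\mathbf C_0\le bI$ be the covariance of $X$ given $Z'$ when $X$ has law $\Gamma_r$. By the chain rule, the relative entropy of the two conditional laws has mean at most $H(P_r|\Gamma_r)$. Thus (F7) and Lemma \ref{entropy} give \eqref{g1} on the event $\|\mathbf C\|\lesssim\tau$. The rest is negligible by the Cauchy-Schwarz inequality.

\smallskip
\emph{The conditional means.} The derivative of $a'$ in $Z'$ is $4\Lambda\Cov(X,Y\mid Z')$. Its Hilbert-Schmidt norm is $\lap\Lambda\sqrt n\|\mathbf C\|$. Since $\|\Cov Z'\|\lesssim1/\Lambda$ and $\E a'=0$, inequality \eqref{L4} gives
\begin{equation}\label{g2}
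\E|a'|^4\lap\Lambda^2n^2\tau^4=\Lambda^2k^2\tau^2.
\end{equation}

For $U$ we need a better bound. Let $V=X_1-X_2$ and $d=r_1-r_2$, so that $|d|\lap k^{-1/2}$. Given $Z'$, the density of $X$ is proportional to
\[
\prod F(X_i)\exp\big(-\tfrac12|\Sigma_r|^2-2\Lambda|Y-Z'|^2\big).
\]
Interchanging $X_1$ and $X_2$ multiplies it by $e^{-\ell}$, where
\[
\ell=-d\ip{\Sigma_r}V+\sqrt\Lambda\,d\ip{G'}V+\tfrac12(1+\Lambda)d^2|V|^2.
\]
Since $\E_1\ip{\Sigma_1}V=0$, Lemma \ref{cov} and \eqref{quad} show that $\ip{\Sigma_r}V$ and $|V|^2$ have $L^2(P_1)$-norms $\lap\sqrt k$ and $\lap k$, respectively. By \eqref{comp}, $\E\ell^8\lap\Lambda^8$.

The interchange reverses the sign of $V$. So, given $Z'$, the relative entropy of the law of $\ip Ve$ with respect to that of $-\ip Ve$ is at most $\E[\ell\mid Z']$, for every $e$. By \eqref{reflect},
\[
|\E[V\mid Z']|\lesssim\|\mathbf C\|^{1/2}\big(1+\E[\ell\mid Z']\big).
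\]
As $U=r_1V+dX_2$, this estimate and \eqref{g2} yield
\begin{equation}\label{g3}
\E\big|\E[U\mid Z']\big|^4\lap\Lambda^4\tau^2.
\end{equation}

Let $\Phi'=\E[\tf Q\mid Z']$. We have $\E[X\otimes X\mid Z']=\mathbf C+a'\otimes a'$, and $\mathbf C_0$ does not contribute to the trace-free part. Hence, by \eqref{g1}--\eqref{g3},
\begin{equation}\label{g4}
\E|\Phi'|^2\lap k^2\tau^2(\cE+\Lambda^4).
\end{equation}

\smallskip
\emph{Adding the noise.} Let $\Phi=\E[\tf Q\mid Z]=\E[\Phi'\mid Z]$. Its derivative in $Z$ is $s^{-2}\Cov(\Phi',Z'\mid Z)$, so
\[
|D\Phi|^2\lesssim\|\Cov(Z'\mid Z)\|\,\E[|\Phi'|^2\mid Z].
\]
The vector $Z'-Y-(Z-Y)/\Lambda$ is Gaussian, is independent of $(Y,Z)$, and has covariance at most $I/(4\Lambda)$. Thus
\[
\Cov(Z'\mid Z)\le\Cov(Y\mid Z)+I/(4\Lambda),
\]
which has norm $\lesssim1/\Lambda$ outside an event of negligible probability. That event makes a negligible contribution, since $\Cov(Z'\mid Z)\le s^2I$ by (F2) and $\E|Q|^4\le n^C$ by \eqref{comp}. By (F1) and \eqref{g4},
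\begin{equation}\label{g5}
\E|\Phi-\E\Phi|^2\lap k^2\tau^2(\cE+\Lambda^4)/\Lambda.
\end{equation}

\smallskip
\emph{The mean of $\Phi$.} By \eqref{quad} and \eqref{comp}, $|\E_rX\otimes X-\E_1X\otimes X|\lap\tau$. So \eqref{blocks} gives
\[
|\E\Phi|\lap k(\tau+|\tf J|).
\]
In view of \eqref{g5} and $\tau\le1/\Lambda$, it remains to check that $|\tf J|^2\lap\tau^3\cE$.

If $\delta\ge n$, this follows from $\|J\|\lap\tau^2$. Otherwise, put $\kappa=4b/(1+4b)\le\frac12$. Under $\Gamma_1$, the law of $Y$ given $Z$ has mean $\kappa Z$ and covariance at most $bI$. By (F7), the chain rule and Lemma \ref{entropy}, the vector $v=a-\kappa Z$ satisfies $\E_1|v|^2\lap\tau\cE$. Since $\E_1a\otimes Z=\Cov Y=\tau I+J$, we have
\[
(1-\kappa)J=\kappa\tau I+\E_1a\otimes v.
\]
Therefore $|\tf J|^2\le4\|J\|\,\E_1|v|^2\lap\tau^3\cE$.
\end{proof}

\begin{lemma}\label{hess}
If $2\le\Lambda\le\tau^{-1/2}$, then $A\lap\cE/\Lambda+\Lambda^4$.
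\end{lemma}

\begin{proof}
Conditioning on $r$ as well as on $Z$ can only increase the right-hand side of \eqref{pl1}. So Lemmas \ref{radii} and \ref{gain} give
\[
A_0:=\int|\tf M|^2d\nu\lap\cE/\Lambda+\Lambda^4.
\]

To handle the trace, apply \eqref{pl2} with $m=\frac14\tr J\lap k\tau$. For $r\in\cW$, the polynomial
\[
\ip{x_1}{x_2}+m=r_1r_2(\ip{X_1}{X_2}+m)+(1-r_1r_2)m
\]
has $L^2(P_r)$-norm $\lap\tau\sqrt n$, by \eqref{blocks}, \eqref{quad} and \eqref{comp}. The other values of $r$ make a negligible contribution. Hence
\[
\big\|k|\nabla f|^2-m'\big\|_{L^2(\nu)}\lap\sqrt n
\]
for some number $m'$ with $|m'|\lap k$. The mean $z=k\int|\nabla f|^2d\nu$ then satisfies $z\lap k+\sqrt n$, so $z^2\lap n+kz$. By Lemma \ref{volume},
\[
k^2\int|\nabla f|^4d\nu\lap n+kz\lap n(1+\tau^2A).
\]

Bochner's formula on the sphere for $w^2=e^{-2kf}$ reads
\[
\int(\Delta f-2k|\nabla f|^2)^2d\nu=\int\big(|\nabla^2f-2k\nabla f\otimes\nabla f|^2+(n-2)|\nabla f|^2\big)d\nu.
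\]
Together with \eqref{point} and Lemma \ref{volume}, it gives
\[
A-A_0=\frac1n\int(\tr(M-I))^2d\nu\lap1+\Big(\frac1n+\tau^2\Big)A.
\]
The last term can be absorbed into the left-hand side, so $A\lap A_0+1$.
\end{proof}

\section{Contraction}

The estimates above have additive errors, so they cannot show by themselves that $K$ is an ellipsoid. This is done by the next two lemmas, which do not use the position \eqref{pos}. Put
\[
\omega=\Big\|\frac{\rho^{n/2}}{\|\rho^{n/2}\|_2}-1\Big\|_2,\qquad
\varepsilon=\frac{\|\Delta w\|_2}{k\int w\,d\sigma},
\]
where the norms are taken with respect to $\sigma$.

\begin{lemma}\label{polar}
We have $\omega\lesssim\varepsilon$.
\end{lemma}

\begin{proof}
Dilate $K$ so that $\int w\,d\sigma=1$. By the Blaschke-Santal\'o inequality, $\int\rho^nd\sigma\le(\int w^{1/\tau}d\sigma)^{-1}\le1$. Thus $\omega^2\le2-2\int\rho^{n/2}d\sigma$. Applying the area inequality to the preimage under $\mathcal T$ of the set $\{|y|\,\|y\|_K\le1\}$, we get
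\begin{equation}\label{half}
\int\rho^{n/2}d\sigma\ge\int e^{nf/2}(1+|\nabla f|^2)^{-n/4}\det M\,d\sigma.
\end{equation}

Let
\[
\Theta=k^{-2}\big(n^2(w-1)^2+n|\nabla w|^2+|\nabla^2w|^2+(\Delta w)^2\big).
\]
The spectral gap of the sphere and Bochner's formula give $\int\Theta\,d\sigma\lesssim\varepsilon^2$. We have $f=-k^{-1}\log w$ and $\nabla^2f=-\nabla^2w/(kw)+k\nabla f\otimes\nabla f$. So, at the points where $\Theta$ is below a small absolute constant $c$,
\[
nf=-\frac{w-1}\tau+O(\Theta),\qquad \tr(M-I)=-\frac{\Delta w}k+O(\Theta),
\]
and $n|\nabla f|^2+|M-I|^2\lesssim\Theta$. At these points, the integrand on the right of \eqref{half} is at least
\[
1-\frac{w-1}{2\tau}-\frac{\Delta w}k-C\Theta.
\]
This expression is at most $1+2\sqrt\Theta-C\Theta$, which is negative for $\Theta\ge c$ if $C$ is large. Since $\det M\ge0$, the lower bound holds almost everywhere. Integrating it, we get $\int\rho^{n/2}d\sigma\ge1-C\varepsilon^2$.
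\end{proof}

\begin{lemma}\label{contr}
Let $N\ge L^2$, and let $\tau N^4$ be smaller than a suitable absolute constant. If $K$ satisfies \eqref{main} and
\begin{equation}\label{near}
\Big(\frac{\vol_nK}{\vol_nB_2^n}\Big)^\tau\int h^{-k}d\sigma\ge e^{-\tau N},
\end{equation}
then $K$ is an ellipsoid.
\end{lemma}

\begin{proof}
Normalize $\int\rho^nd\sigma=1$, and pass to an $SL(n)$-image of $K$ that maximizes $\int h^{-k}d\sigma$. (For $k=1$, this position is used in \cite[Lemma 2.1]{S5}.) The maximum exists because $\int|T^*\theta|^{-n}d\sigma=1$, while $|T^*\theta|^{-k}\to0$ in measure as $T\to\infty$ in $SL(n)$. Inequality \eqref{near} still holds. The maximized quantity is proportional to $\int w(y)e^{-|(T^*)^{-1}y|^2/2}dy$, and its first variation shows that $w$ has no harmonic of degree $2$.

\smallskip
\emph{The large values of $\rho$.} Let $\chi=(1-h^{-k})/\tau$. Then $\int\chi\,d\sigma\le N$ and $\chi\ge1-h^{-n}$. Since $\int h^{-n}d\sigma\le1$, we get $\int\chi_+d\sigma\le N+1$. By Markov's inequality, $h^n\le e^{40N}$ on a closed set $\Omega$ with $\sigma(\Omega)\ge0.9$. If $\alpha(\theta)$ is the spherical distance from $\theta$ to $\Omega$, then
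\[
\rho^n\le e^{40N}\cos^{-n}\alpha\le\exp\big(40N+\tfrac n2\tan^2\alpha\big).
\]

Let $\alpha_0=1/\sqrt n$, and let $\beta=\arcsin\theta_1$ be the latitude. Its density is at most $\sqrt n\cos^{n-2}\beta$, and $\sigma\{\beta\le\alpha_0\}<0.9$ for large $n$. By the spherical isoperimetric inequality, $\alpha$ is stochastically dominated by $(\beta-\alpha_0)_+$. In particular, $\alpha\le\frac\pi2-\alpha_0$ and $\rho\lesssim\sqrt n$. Since $\cos(\alpha+\alpha_0)/\cos\alpha\le e^{-\sin\alpha_0\tan\alpha}$, the substitution $y=\tan\alpha$ gives, for $s>0$,
\[
\int_{\{\sqrt n\tan\alpha>s\}}\cos^{-n}\alpha\,d\sigma\le\sqrt n\int_{s/\sqrt n}^\infty e^{-\sqrt n\,y/2}dy=2e^{-s/2}.
\]

Take $s=160N$, $t=40N+s^2/2$ and $\mathcal B=\{\rho^n>e^t\}$. Then $\tau t^2$ is small, and
\[
\mu:=\int_{\mathcal B}\rho^nd\sigma\le\min(e^{-L^2},4\omega^2),\qquad
\int u\,d\sigma\ge e^{-\tau t}(1-\mu)\ge\frac12.
\]
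Split $u-1=u'+u''$, where $u''=(u-1)\mathbf 1_{\mathcal B}$. Let $u'_{2j}$ be the harmonic of degree $2j$ of $u'$. By \eqref{eq} and the choice of position,
\begin{equation}\label{eps}
k\varepsilon\lesssim\sum_{j\ge2}nj^2\lambda_j\|u'_{2j}\|_2+\|\Delta\cF u''\|_2.
\end{equation}

\smallskip
\emph{The bounded part.} We have $|u'|\le|\rho^{n/2}-1|\cdot(\rho^{n/2}+1)\mathbf 1_{\mathcal B^c}$. The second factor is $\lesssim1$ in $L^{2+2/t}$ and $\lesssim e^t$ in $L^\infty$. So $\|u'\|_{(2t+2)/(2t+1)}\lesssim\omega$ and $\|u'\|_2\lesssim e^t\omega$. Gaussian hypercontractivity, written in polar coordinates, gives $\|P\|_{2t+2}\le(2t+1)^j\|P\|_2$ for spherical harmonics $P$ of degree $2j$. By duality,
\[
\|u'_{2j}\|_2\lesssim\min\big((3t)^j,e^t\big)\,\omega.
\]

Let $j_0=\lceil10t\rceil$. By \eqref{lambda}, $\lambda_j\le2\tau(6j\tau)^{j-1}$. Since $18j_0t\tau\le\frac12$, the terms with $2\le j\le j_0$ in \eqref{eps} add up to $\lesssim nt^2\tau^2\omega=k\tau t^2\omega$. For $j\ge j_0$, we have
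\[
\frac{\lambda_{j+1}}{\lambda_j}=1-\frac{n-2k}{n-k+2j}\le1-\frac4{j+1}\le\Big(\frac j{j+1}\Big)^4.
\]
Thus $\lambda_j\lesssim\tau2^{-j_0}(j_0/j)^4$, and these terms add up to $\lesssim kj_0^32^{-j_0}e^t\omega\lesssim ke^{-t}\omega$.

\smallskip
\emph{The unbounded part.} Every even bounded function $v$ satisfies
\[
\|\cF v\|_2\le\|v\|_{n/(n-k)}.
\]
Indeed, let $\widetilde v$ be its $(k-n)$-homogeneous extension. Then $\|\cF v\|_2^2$ is a fixed multiple of $\iint\widetilde v(y)\widetilde v(z)e^{-|y-z|^2/2}dy\,dz$. The symmetric decreasing rearrangement of $|\widetilde v|$ is $\|v\|_{n/(n-k)}|y|^{k-n}$, and $\cF1=1$. So the claim is a case of the Riesz rearrangement inequality.

Hence $\|\cF u''\|_2\le\mu^{1-\tau}$. On the other hand, \eqref{lambda} and $\rho\lesssim\sqrt n$ give
\[
\|(-\Delta)^{n/8}\cF u''\|_2\le(2n)^{n/4}\|u''\|_2\le(2n)^{n/4}(C\sqrt n)^n.
\]
Interpolating between these two bounds, we get
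\[
\|\Delta\cF u''\|_2\lesssim n^6\mu^{(1-\tau)(1-8/n)}\le n^6\mu^{3/4}\lesssim n^6e^{-L^2/4}\omega.
\]

Now \eqref{eps} and Lemma \ref{polar} show that
\[
\omega\lesssim\big(\tau t^2+e^{-t}+n^6e^{-L^2/4}\big)\,\omega.
\]
The factor in parentheses is as small as we wish. So $\omega=0$, and the chosen image of $K$ is a ball.
\end{proof}

\section{A solution in almost proportional codimension}\label{sec:sol}

We can now prove part (i) of the Theorem. Put $K$ in the position \eqref{pos}. By Lemma \ref{volume}, $\cE\lap A+1$. So Lemma \ref{hess} gives an absolute constant $C_1\ge1$ such that
\[
A\le C_1L^{C_1}\Big(\frac{A+1}\Lambda+\Lambda^4\Big)\qquad\text{for }2\le\Lambda\le\tau^{-1/2}.
\]
The choice $\Lambda=2C_1L^{C_1}$ is admissible when $C_*$ is large, and it yields $A\lap1$. By Lemma \ref{volume} again, $\delta\lap1$ and $\eta\lap\tau^2$.

The definition of $\delta$ and Jensen's inequality give
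\[
\frac{\vol_nK}{\vol_nB_2^n}\ge e^{-\delta}b^{n/2},\qquad
\int h^{-k}d\sigma=b^{-k/2}\int g^{-3/4}d\nu\ge b^{-k/2}e^{-\eta}.
\]
Therefore \eqref{near} holds with $N=L^2+\delta+\eta/\tau\lap1$. If $C_*$ is large enough, Lemma \ref{contr} applies, and $K$ is an ellipsoid.

\section{A solution near the Euclidean ball}

To prove part (ii), fix $n$ and $k<n/2$. In this section constants may depend on $n$. Let $h_0$ and $\rho_0$ be the means of $h$ and $\rho$ on the sphere. We use two facts from \cite{ANRY}.

First (\cite[Sections 4 and 8]{ANRY}), given a small $\varepsilon>0$, every symmetric convex body close enough to the ball has a linear image for which $|\rho-1|\le\varepsilon$ and the harmonic of degree $2$ of $\rho$ has norm $O(\varepsilon\|\rho-\rho_0\|_2)$.

Second (\cite[Lemma 3]{ANRY}), let $\mathfrak M$ multiply the harmonics of degree $m$ by $\mu_m$, where $\max|\mu_m|<1$ and $\mu_m\to0$. Then there is $\varepsilon_0>0$ such that the only symmetric convex bodies with
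\[
|\rho-1|\le\varepsilon_0,\qquad\|h-h_0-\mathfrak M(\rho-\rho_0)\|_2\le\varepsilon_0\|\rho-\rho_0\|_2
\]
are balls.

Take the linear image given by the first fact. Then $|h-1|\le\varepsilon$ too. Linearizing the two sides of \eqref{eq} and using the $L^2$-boundedness of $\cF$, we get
\[
\|k(h-h_0)+(n-k)\cF(\rho-\rho_0)\|_2=O\big(\varepsilon\|h-h_0\|_2+\varepsilon\|\rho-\rho_0\|_2\big).
\]
For small $\varepsilon$, this implies $\|h-h_0\|_2=O(\|\rho-\rho_0\|_2)$. Put
\[
\mu_{2j}=(-1)^{j+1}\frac{n-k}k\lambda_j=(-1)^{j+1}\prod_{i=1}^{j-1}\frac{k+2i}{n-k+2i}\qquad(j\ge2),
\]
and $\mu_m=0$ for all other $m$. Since $k<n-k$, we have $\max|\mu_m|<1$ and $\mu_m\to0$. Also,
\[
\|h-h_0-\mathfrak M(\rho-\rho_0)\|_2=O(\varepsilon\|\rho-\rho_0\|_2).
\]
By the second fact, the chosen image of $K$ is a ball if $\varepsilon$ is small enough.

\section{The middle dimension}

It remains to prove part (iii). We start with a Radon curve that is symmetric about both coordinate axes. Planar bodies with this symmetry will be described by their radial functions of the polar angle $t\in[0,\frac\pi2]$.

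Let $D_0$ be such a body, smooth, positively curved and close to the unit disc. Assume that $\rho_{D_0}=1$ outside $[\frac\pi{16},\frac{3\pi}{16}]$, but not identically. Outside this interval the normals are radial, so $\rho_{D_0^\circ}=1$ there too. Define $D$ by
\[
\rho_D(t)=\rho_{D_0}(t)\quad(t\le\tfrac\pi4),\qquad
\rho_D(t)=\rho_{D_0^\circ}(\tfrac\pi2-t)\quad(t\ge\tfrac\pi4).
\]
The boundary of $D$ is smooth and positively curved. It is not an ellipse, since it contains circular arcs without being a circle. Polarity acts on each of the two arcs separately, so $\rho_{D^\circ}(t)=\rho_D(\frac\pi2-t)$. In other words, $D^\circ$ is obtained from $D$ by interchanging the coordinates.

Let $n=2k$ and
\[
K=\{(y,z)\in\R^k\times\R^k:\ (|y|,|z|)\in D\}.
\]
This convex body is not an ellipsoid and can be made arbitrarily close to the ball. Its polar is $K^\circ=\{(y,z):(|z|,|y|)\in D\}$.

Let $E$ be a $k$-dimensional subspace. Diagonalize the form $|y|^2$ on $E$. This gives orthonormal bases $(e_i)$ and $(e_i')$ of the two factors such that $E$ is spanned by the vectors $e_i\cos t_i+e_i'\sin t_i$, $1\le i\le k$. The orthogonal map $e_i\mapsto e_i'$, $e_i'\mapsto-e_i$ takes $E^\perp$ to $E$ and $K$ to $K^\circ$. Hence $K\cap E^\perp$ and $K^\circ\cap E$ are congruent, and \eqref{main} holds with $C=1$.

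\section{Appendix I. Log-concave and Gaussian measures}

Below, $X$ is a log-concave random vector in $\R^d$, $d\le4n$, and $L=\log n$. Linear images, independent sums, and conditional laws given linear images of log-concave vectors are log-concave. For the classical inequalities used in this paper, see \cite{BGL,BGVV}.

\smallskip
(F1) (Klartag \cite{Kl}.) We have
\[
\Var\phi(X)\lesssim L\|\Cov X\|\,\E|D\phi(X)|^2
\]
and $\Ent X\ge\frac12\log\det\Cov X-\frac d2\log(CL)$. The factor $L$ has recently been removed (see \cite{BKL}), but we do not need this. If $\phi$ is vector-valued with mean zero, we can apply the Poincar\'e inequality to its coordinates and to $|\phi|^2$, which gives
\begin{equation}\label{L4}
\E|\phi|^4\lesssim L^2\|\Cov X\|^2\,\E|D\phi|^4.
\end{equation}

(F2) (Brascamp-Lieb.) If the density of $X$ is $e^{-|y|^2/(2s^2)}$ times a log-concave function, then $\Var\phi(X)\le s^2\E|D\phi(X)|^2$.

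\smallskip
(F3) (Carbery-Wright \cite{CW}.) If $p$ is a polynomial of degree at most $2$, then $(\E|p(X)|^8)^{1/8}$ is at most an absolute constant times the median of $|p(X)|$.

\smallskip
(F4) (The B-theorem of Cordero-Erausquin, Fradelizi and Maurey \cite{CFM}.) If $\phi$ is an even log-concave function, then $t\mapsto\int\phi(y)\exp(-e^{2t}|y|^2/2)\,dy$ is log-concave.

\smallskip
(F5) (Chen-Dafnis-Paouris \cite{CDP}.) Let $(y_1,\dots,y_4)$ be a centered Gaussian vector whose covariance is at least half of its block-diagonal part. Then $\E\prod\phi_i(y_i)\ge\prod(\E\phi_i(y_i)^{1/2})^2$ for all $\phi_i\ge0$.

\smallskip
(F6) Let $\gamma$ be the standard Gaussian measure, and let $W$ be the quadratic transport distance. Talagrand's inequality states that $W(\mu,\gamma)^2\le2H(\mu|\gamma)$. Mikulincer \cite[Theorem 1]{Mi} proved that if $\mu$ is centered, has finite relative entropy, and has Poincar\'e constant $C_P$, then
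\[
H(\mu|\gamma)\lesssim(1+C_P)\big(2H(\mu|\gamma)-W(\mu,\gamma)^2\big).
\]

(F7) If $\mu$ has mean $a$ and covariance $\mathbf C$, and $\gamma_0=N(a_0,\mathbf C_0)$, then
\[
H(\mu|\gamma_0)\ge\frac{|a-a_0|^2}{2\|\mathbf C_0\|}+\frac{|\mathbf C-\mathbf C_0|^2}{4\max(\|\mathbf C\|,\|\mathbf C_0\|)^2}.
\]
Indeed, the left-hand side is smallest when $\mu$ is Gaussian. In that case the bound follows from the explicit formula and Taylor's formula for $-\log\det$.

\smallskip
We also need one elementary observation. If a real log-concave variable $V$ has law $\mu$, and $-V$ has law $\mu^-$, then
\begin{equation}\label{reflect}
|\E V|\lesssim(\Var V)^{1/2}\big(1+H(\mu|\mu^-)\big).
\end{equation}
To see this, assume that $\E V>0$ and $\Var V=1$. Then $\mathbb P(V>0)\ge1/e$ and $\mathbb P(V<0)\le Ce^{-c\E V}$. Looking only at the sign of $V$, we get
\[
H(\mu|\mu^-)\ge\mathbb P(V>0)\log\frac1{\mathbb P(V<0)}-\log2,
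\]
and \eqref{reflect} follows.

\section{Appendix II. The covariance after a noisy observation}

Let $X$ be isotropic and log-concave in $\R^{4n}$. Klartag and Lehec \cite[Theorem 61]{KL} showed that, for $t=c_0/L^2$ with a small absolute constant $c_0$,
\begin{equation}\label{KL}
\mathbb P\big(\|\Cov(X\mid\sqrt tX+G)\|\ge2\big)\le e^{-L^2}.
\end{equation}
Here and below, $G$ and $\widetilde G$ are independent standard Gaussian vectors of the appropriate dimensions. We need a version of \eqref{KL} in which only a part of $X$ is observed.

\begin{lemma}\label{op}
Let $X$ be centered and log-concave in $\R^{4n}$, with $0<\Cov X\le\kappa I$. Let $Z=BX+G$, where $\kappa\|B\|^2\le c_0/L^2$. Then $\|\Cov(X\mid Z)\|\le4\kappa$ outside an event of negligible probability, and $\E\|\Cov(X\mid Z)\|^4\lesssim\kappa^4$.
\end{lemma}

\begin{proof}
Replacing $X$ by $(\Cov X)^{-1/2}X$, we may assume that $X$ is isotropic and $\kappa=1$. Let $t=c_0/L^2$, $\widetilde B=(tI-B^*B)^{1/2}$ and $\widetilde Z=\widetilde BX+\widetilde G$. The law of $X$ given $(Z,\widetilde Z)$ depends only on $B^*Z+\widetilde B\widetilde Z$, which is $tX$ plus an independent $N(0,tI)$ vector. So \eqref{KL} applies to $\mathbf C=\Cov(X\mid Z,\widetilde Z)$. Also, $\|\mathbf C\|\le1/t$ by (F2). By Markov's inequality,
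\[
\E[\|\mathbf C\|^2\mid Z]\le9
\]
outside an event of probability at most $t^{-2}e^{-L^2}$.

Fix a value of $Z$ for which this holds. Let $\lambda=\|\Cov(X\mid Z)\|$, and let $e$ be a corresponding unit eigenvector. Given $Z$, the vector $\widetilde Z$ is log-concave with covariance at most $(1+t\lambda)I$. The gradient of $\E[\ip Xe\mid Z,\widetilde Z]$ in $\widetilde Z$ is $\widetilde B\mathbf Ce$. The law of total variance and (F1) give
\[
\lambda\le3+CLt(1+t\lambda),
\]
so $\lambda\le4$ for large $n$.

On the exceptional event, we use $\|\Cov(X\mid Z)\|\le\E[|X|^2\mid Z]$ and $\E|X|^{16}\lesssim n^8$. By the Cauchy-Schwarz inequality, its contribution to the fourth moment is negligible.
\end{proof}

\end{document}
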